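\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathfrak p}\newcommand{\PP}{\mathfrak P}\newcommand{\s}{\mathbf s}
\newcommand{\Lie}{\operatorname{Lie}}\newcommand{\End}{\operatorname{End}}
\newcommand{\Spin}{\operatorname{Spin}}\newcommand{\scl}{\operatorname{sc}}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\medskip\noindent{\it Proof:}\ }
\newcommand{\qed}{\hfill$\square$\par}
\begin{document}

\begin{center}{\Large Lang--Trotter bounds via Shimura varieties of Hodge type}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf ABSTRACT.} Let $E$ be an elliptic curve without complex multiplication over a number field. We prove that the number of primes of norm at most $x$ at which the Frobenius of $E$ has a given trace $a$ is $O(x^{3/4+\varepsilon})$, uniformly in $a$. No unproved hypothesis is used. For $a\neq 0$ the earlier unconditional bounds saved only a power of $\log x$, and the Riemann hypothesis for Dedekind zeta functions gave the exponent $4/5$. We attach to $E$ many Kuga--Satake abelian varieties, each marked by an endomorphism of its Lie algebra. They are in general position in characteristic $0$, but most of them collide modulo every prime of trace $a$.

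\medskip\noindent{\bf MSC (2020).} 11G05, 11G18, 11J89, 11N05, 14G35, and 14G40.

\medskip\noindent{\bf KEY WORDS.} Elliptic curves, $F$-isocrystals, Lang--Trotter conjecture, Shimura and Kuga--Satake varieties, lattices, and interpolation determinants.

\section*{1. Introduction}

Let $K\subset\C$ be a number field. Let $E$ be an elliptic curve over $K$ such that $\End(E_{\C})=\Z$. For a prime $\p$ of $K$ of good reduction, let $q_\p$ be its norm and let $a_\p\in\Z$ be the trace of the Frobenius endomorphism of the reduction $E_\p$. If $q_\p$ is a prime number $p$, then the {\it $F$-isocrystal} of $E_\p$ over $\F_p$ is determined by the polynomial $T^2-a_\p T+p$. Over $\overline{\F}_p$ only its {\it Newton polygon} is left.

The Manin problem asks which $F$-isocrystals occur when $p$ is fixed and the abelian variety varies. Vasiu formulated and studied it for {\it Shimura varieties of Hodge type} in [28]; see also [13]. In this paper we consider the opposite direction. We fix the abelian variety, we let $p$ vary, and we ask how often a prescribed Frobenius occurs. For elliptic curves this means estimating
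$$\pi_{E,a}(x):=\#\{\p\mid q_\p\le x,\ a_\p=a\},\qquad a\in\Z .$$
For $K=\Q$, Lang and Trotter conjectured in [17] that $\pi_{E,a}(x)$ is either bounded or asymptotic to a constant multiple of $\sqrt x/\log x$. We use Shimura varieties of Hodge type of large dimension to prove the following upper bound.

\hd{1.1. Main Theorem.} {\it For each $\varepsilon>0$ there exists a constant $C=C(K,E,\varepsilon)$ such that for all $a\in\Z$ and all $x\ge 1$ we have}
$$\pi_{E,a}(x)\le C\,x^{3/4+\varepsilon}.$$

\hd{1.2. Earlier work.} Suppose that $K=\Q$ and $a\ne0$. Serre obtained the first bounds from the effective Chebotarev theorem (see [26]). After improvements by Wan and by V. K. Murty, the best unconditional bound we know of is $O(x\log\log x/(\log x)^2)$, due to Thorner and Zaman (see [27]). Under the Riemann hypothesis for Dedekind zeta functions, the exponent $4/5$ was reached in [22] and the logarithmic factor was improved in [29]. The exponent $3/4$ follows from the Riemann hypothesis for all symmetric power $L$-functions of $E$ (cf. [24]). Smaller exponents follow if one assumes a pair correlation conjecture as well (see [23]).

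The case $a=0$ corresponds to the supersingular Newton polygon, and for it Main Theorem 1.1 is not new. Here $O(x^{3/4})$ is known unconditionally by work of Elkies, Kaneko, and M. R. Murty (see [7] and [12]). Their argument uses a short element of a quaternion order, and such an element is not available at an ordinary prime. To our knowledge, Main Theorem 1.1 is the first unconditional power saving for $a\neq0$. It does not reach the conjectured exponent $1/2$.

\hd{1.3. The basic result.} We write $dv$ for the map induced on Lie algebras by an endomorphism $v$. For $X\ge1$ and $t\in\Z$, let $\mathcal P(X,t)$ be the set of primes $\p$ of good reduction such that the geometric fibre of $E_\p$ has an endomorphism $v$ with
$$\operatorname{Tr}(v)=0,\qquad 0<\deg(v)\le X,\qquad dv=t\bmod\p .$$

\hd{1.3.1. Theorem.} {\it For each $\varepsilon>0$ there exists a constant $C=C(K,E,\varepsilon)$ such that for all $X\ge1$ and all $t\in\Z$ with $|t|\le\sqrt X$ we have}
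$$\sum_{\p\in\mathcal P(X,t)}\log q_\p\le C\,X^{3/4+\varepsilon}.$$

Main Theorem 1.1 follows by taking $v$ to be $a$ minus twice the Frobenius. We list two consequences. The first one concerns the {\it anomalous primes} of Mazur (see [20]).

\hd{1.3.2. Corollary.} {\it {\bf (a)} The number of $\p$ with $q_\p\le x$ whose residue characteristic divides the number of rational points of $E_\p$ is $O(x^{3/4+\varepsilon})$.

{\bf (b)} If $0<\delta<1/4$, then the number of $\p$ with $q_\p\le x$ and $|a_\p|\le q_\p^{1/4-\delta}$ is $O(x^{1-\delta+\varepsilon})$.}

\hd{1.4. On the proof.} Let $W$ be a lattice of trace $0$ endomorphisms of $H_1(E(\C),\Z)$. We rescale its form by $m^2$, where $m$ is slightly larger than $\sqrt X$, and we embed it in many ways into one fixed lattice $L$ of signature $(r+8,2)$. Each embedding defines a point of the Shimura variety of spinor similitudes of $L$. Its Kuga--Satake abelian variety $B$ is isogenous to a power of $E$. We mark $B$ with an endomorphism of $\Lie(B)$ which depends on $t$ and on a vector of $L$ of length about $R:=X^{\varepsilon}$. In this way we get about $(m^3R)^r$ points of height $O(\log X)$ on a fixed variety of dimension about $2r$ (see Section 3).

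In Section 4 we show that these points have only $O(m^{3r+60})$ distinct reductions at each prime in $\mathcal P(X,t)$. If $r$ is large, then this is far less than their number. In Section 5 we show that in characteristic $0$ they impose independent conditions on modular forms of weight about $m^{3/2}$. In Section 6 we apply the product formula to the resulting non-zero determinant.

Interpolation determinants are due to Laurent and to Bombieri and Pila (see [18] and [2]), and we use them in the language of Bost (see [3]). Adding up congruences at many primes is the principle of [10] and [25]. The Kuga--Satake construction is as in [6], and the endomorphisms defined by lattice vectors are the special endomorphisms of [15]. Embedding varying lattices into a fixed one is the form of Zarhin's trick used in [5]. As in [7], we lift endomorphisms to curves with complex multiplication. The new ingredients are the marking, Proposition 4.1, and Lemma 5.1.

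\section*{2. Preliminaries}

Subsection 2.1 fixes notations. Subsections 2.2 and 2.3 list the known results we need. Subsection 2.4 introduces the modular forms that serve as coordinates.

\hd{2.1. Notations and conventions.} We have $\overline\Q\subset\C$. Implied constants may depend on $K$, $E$, $\varepsilon$, and the integer $r$ of Section 3. They never depend on $X$, $t$, $m$, or $\p$. A {\it lattice} is a free $\Z$-module $\Lambda$ of finite rank with a non-degenerate, $\Z$-valued, symmetric bilinear form $\langle\ ,\ \rangle$. Let $Q(x):=\langle x,x\rangle$, let $\Lambda^*$ be the dual of $\Lambda$, and let $\det(\Lambda):=[\Lambda^*:\Lambda]$. Let
$$e_0:=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad e_1:=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad e_2:=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad W:=\Z e_0\oplus\Z e_1\oplus\Z e_2 .$$
These matrices anticommute, $e_0e_1e_2=1$, and $2M_2(\Z)\subset\Z\oplus W$. We endow $W$ with the form $Q(w):=\det(w)=-w^2$. Thus $W$ is unimodular, with Gram matrix $\operatorname{diag}(1,-1,-1)$.

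For $\tau$ in the upper half plane we identify $\R^2$ with $\C$ via $(x_1,x_2)\mapsto x_1+x_2\tau$. Let $J_\tau\in W_\R$ be the resulting complex structure and let $E_\tau:=\R^2/\Z^2$. The nilpotent matrix
$$\omega_\tau:=\begin{pmatrix}\tau&\tau^2\\-1&-\tau\end{pmatrix}=-\frac{\tau^2+1}{2}\,e_0+\tau e_1+\frac{\tau^2-1}{2}\,e_2$$
satisfies $J_\tau\omega_\tau=-i\omega_\tau=-\omega_\tau J_\tau$. The vectors $\omega_\tau,\overline\omega_\tau,J_\tau$ form a basis of $W_\C$. We fix $\tau$ and an isomorphism $E_\C\simeq E_\tau$, and we write $J:=J_\tau$ and $\omega:=\omega_\tau$.

\hd{2.2. Four known results.}

{\bf (a)} (Deuring; see [16, Ch. 13, Thm. 14].) Let $\PP$ be a place of $\overline\Q$ above a prime number $p$. Each pair formed by an elliptic curve over the residue field $\overline\F_p$ and by one endomorphism of it lifts to the valuation ring $O_\PP$.

{\bf (b)} (Masser; a consequence of [19, Thm. I].) As $E$ is defined over $\overline\Q$ and has no complex multiplication, there exists $c>0$ with the following property. If $0\ne G\in\Z[T]$ has degree at most $2$ and coefficients of absolute value at most $A$, with $A\ge2$, then $|G(\tau)|\ge\exp(-c\log^4A)$.

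{\bf (c)} (Ko; see [14].) A positive definite quadratic form in $4$ variables with integral Gram matrix is a sum of $7$ squares of linear forms with integral coefficients.

{\bf (d)} (Minkowski's second theorem and [11].) Let $\mathcal R\subset\R^3$ be a symmetric convex body. Let $n_1\ge n_2\ge n_3$ be the inverses of its successive minima with respect to $\Z^3$. Then $n_1n_2n_3\asymp\operatorname{vol}(\mathcal R)$. If $n_3\ge1$, then $\#(2\mathcal R\cap\Z^3)\ll n_1n_2n_3$.

\hd{2.3. Lemma.} {\it For $\Delta\ge1$, there are $O_n(\Delta^{n/2+1})$ isometry classes of positive definite lattices of rank $n$ and of determinant at most $\Delta$.}

\pf A Minkowski reduced Gram matrix $(a_{ij})$ satisfies $1\le a_{11}\le\dots\le a_{nn}$, $|a_{ij}|\le a_{ii}/2$ for $i<j$, and $\prod_ia_{ii}\ll_n\Delta$ (see [4, Ch. 12]). There are $O_n(\Delta\log^{n-1}(2\Delta))$ possible diagonals. Each one can be completed in $\ll_n\prod_ia_{ii}^{n-i}\le\prod_ia_{ii}^{(n-1)/2}\ll_n\Delta^{(n-1)/2}$ ways. \qed

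\hd{2.4. Siegel moduli schemes.} Let $\mathcal M$ be the $\Z[\frac12]$-scheme which parametrizes principally polarized abelian schemes $B$ of a fixed dimension $g$, with a basis of $B[4]$. Let $\mathcal V\to\mathcal M$ be the total space of the vector bundle $\End(\Lie(B))$. Thus a point of $\mathcal V$ is a point of $\mathcal M$ together with a linear endomorphism $\chi$ of $\Lie(B)$. Let $\mathcal L:=\det(\Lie(B))^{-1}$. Over $\C$ we endow $\mathcal L$ with the Faltings metric and $\Lie(B)$ with the hermitian form of the polarization.

\hd{2.4.1. Lemma.} {\it There exist $\nu\ge1$ and finitely many sections $\Theta_j\in H^0(\mathcal V,\mathcal L^\nu)$, each homogeneous of degree $0$ or $1$ in $\chi$, with the following three properties.

{\bf (a)} They define an immersion of $\mathcal V_\C$ into a projective space.

{\bf (b)} On $\mathcal V(\C)$ we have $\|\Theta_j\|\ll1+\|\chi\|$.

{\bf (c)} Let $b$ be a point of $\mathcal V$ over a number field. If $B$ is semistable and $\chi$ preserves the Lie algebra of its N\'eron model, then $\Theta_j(b)$ is integral with respect to this model at all finite places.}

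\pf Let $\overline{\mathcal M}$ be the normalization in $\mathcal M$ of a toroidal compactification over $\Z$ of the Siegel moduli stack. It is proper over $\Z$ and $B$ extends to a semiabelian scheme over it (see [9, Ch. IV, Thm. 5.7]). Thus $\Lie(B)$ and $\mathcal L$ extend to it. The proper morphism from $\overline{\mathcal M}_\Q$ to the minimal compactification is an isomorphism over $\mathcal M_\Q$, and a power of $\mathcal L$ is the pullback of an ample line bundle (see [9, Ch. V, Sect. 2]).

We consider the sections of $\mathcal L^\nu$ and of $\End(\Lie(B))^*\otimes\mathcal L^\nu$ over $\overline{\mathcal M}_\Q$ that vanish on the boundary. If $\nu$ is large and divisible, then the first ones embed $\mathcal M_\Q$ and the second ones generate their bundle over $\mathcal M_\Q$. We choose bases of these two spaces and we clear denominators on $\overline{\mathcal M}$. Then (a) holds. Property (b) says that cusp forms are bounded; it holds because the metrics have at most logarithmic growth along the boundary (see [21]). Property (c) follows from the properness of $\overline{\mathcal M}$ and the uniqueness of semiabelian models. \qed

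\section*{3. Marked Kuga--Satake varieties}

Let $r\ge1$. Let $m$ be a power of $2$ and let $N:=2m^2$. Let $X$ and $t$ be as in Theorem 1.3.1. Let $t_1:=t$ if $t\ne0$, and let $t_1:=1$ if $t=0$. In Subsections 3.1 to 3.3 we construct morphisms from a modular curve to $\mathcal V$. Subsection 3.4 describes them by periods.

\hd{3.1. The Clifford algebra.} Let $L$ be the lattice with orthogonal basis $f_0,f_1,f_2,c_1,\dots,c_{r+7}$, where $Q(f_1)=Q(f_2)=-1$ and $Q$ is $1$ on the other basis vectors. Let $H$ be its Clifford algebra over $\Z$; thus $x^2=Q(x)$ for $x\in L$. Its rank is $2g:=2^{r+10}$, and we use Subsection 2.4 for this $g$. We fix a basis of $\frac14H/H$.

Let $x\mapsto x^\dagger$ be the anti-involution of $H$ that fixes $L$. Let $\scl(x)$ be the coefficient of $1$ in the expansion of $x$ in monomials. The trace of the left multiplication by $x$ is $2g\scl(x)$. The form
$$\psi(x,y):=\scl(xf_1f_2y^\dagger)$$
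is perfect and alternating, and $\psi(cx,y)=\psi(x,c^\dagger y)$. The monomials are orthogonal for the form $\psi(f_1f_2x,y)$, and each of them has square $-1$ for it. Indeed, a monomial $x$ anticommutes with $f_1f_2$ exactly when $xx^\dagger=-1$, and $(f_1f_2)^2=-1$. Thus this form is definite.

The group $\Spin(L_\R)$ preserves $\psi$ and permutes transitively the negative definite planes of $L_\R$. Therefore, if $x,x'\in L_\R$ are orthogonal and $Q(x)=Q(x')=-1$, then the left multiplication by $xx'$ is a complex structure on $H_\R$ polarized by $\psi$ or by $-\psi$.

\hd{3.2. Marked embeddings.} A {\it marked embedding} is a pair $(\iota,\lambda)$, where $\iota:W\to L$ is a linear map such that $Q(\iota(w))=m^2Q(w)$ and where $\lambda\in L$ is orthogonal to $\iota(W)$. Let
$$z:=-m^{-2}\iota(e_0)\iota(e_1)\iota(e_2)\in H_\Q,\qquad \xi:=N(z+t_1\lambda)\in H .$$
The element $z$ commutes with $\iota(W)$ and anticommutes with $\lambda$. We have $z^2=-m^2$ and $z^\dagger=-z$. For $w\in W_\Q$ let $\rho(w):=\iota(w)z^{-1}$. Then $\rho(w)^2=w^2$ and $\rho(e_0)\rho(e_1)\rho(e_2)=1$. Thus $\rho$ extends to an algebra homomorphism $M_2(\Q)\to H_\Q$, and for $w,w'\in W_\C$ we have
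$$\iota(w)=\rho(w)z,\qquad\rho(ww')=-m^{-2}\iota(w)\iota(w').\leqno(1)$$
Each $e_j$ is up to sign the product of the other two. So (1) implies that $N\rho(M_2(\Z))\subset H$, that $\rho(w)^\dagger=-\rho(w)$ for $w\in W$, and that $\xi$ commutes with the image of $\rho$.

Let $\tau'$ be in the upper half plane. We have $J_{\tau'}=ww'$ for an orthogonal basis $w,w'$ of $J_{\tau'}^\perp$ with $Q(w)=Q(w')=-1$. From (1) and Subsection 3.1 we get that the complex structure $\rho(J_{\tau'})$ and the form $\pm\psi$ make $H_\R/H$ a principally polarized abelian variety with a level $4$ structure. The left multiplication by $\xi$ is an endomorphism of it. By taking $\chi:=d\xi$ we get a point
$$b(\iota,\lambda;\tau')\in\mathcal V(\C).$$

Let $\Gamma:=\Spin(L_\Q)\cap(1+4H)$. It acts on $L$ by conjugation. Its image in $O(L)$ has finite index, as isogenies take arithmetic groups to arithmetic groups (see [1, Thm. 8.9]).

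\hd{3.2.1. Fact.} {\it {\bf (a)} For $\gamma\in\Gamma$ we have $b(\gamma\iota,\gamma\lambda;\tau')=b(\iota,\lambda;\tau')$.

{\bf (b)} The complex structure $\rho(J_{\tau'})$ depends only on the restriction of $\iota$ to $J_{\tau'}^\perp$.}

\pf In (a) the isomorphism is the left multiplication by $\gamma$. Part (b) follows from (1). \qed

\hd{3.3. Integral structure.} Let $\mathcal C$ be the smooth, connected modular curve over $\Z[\frac12,e^{2\pi i/4N}]$ which parametrizes elliptic curves $\mathcal E$ with an isomorphism $\phi:\frac1{4N}\Z^2/\Z^2\simeq\mathcal E[4N]$ that has the same Weil pairing as the standard level structure on $E_\tau$. The upper half plane surjects onto $\mathcal C(\C)$.

\hd{3.3.1. Lemma.} {\it The map $\tau'\mapsto b(\iota,\lambda;\tau')$ is induced by a morphism $\Phi_{\iota,\lambda}:\mathcal C\to\mathcal V$. Its abelian scheme $B$ is a quotient of $\mathcal E^g$ by a subgroup of order at most $N^{2g}$, and its marking is the differential of an endomorphism $\xi$ of $B$. At every complex point of the scheme $\mathcal C$ we have}
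$$\|d\xi\|^2\le2gN^2\bigl(m^2+t_1^2Q(\lambda)\bigr).\leqno(2)$$

\pf Let $H^\flat:=N\rho(M_2(\Z))H$. It is an $M_2(\Z)$-module and $NH\subset H^\flat\subset H$. Thus $H^\flat=\Z^2\otimes S$, where $S$ is free of rank $g$. Via $\phi$ we view $H/H^\flat$ as a subgroup of $\mathcal E\otimes S$. Let $B$ be the quotient. The group $\frac14H/H$ gives its level structure.

As $W$ acts on $H_\Q$ by skew-adjoint operators, $\psi$ is the tensor product of the standard alternating form on $\Z^2$ with a symmetric form on $S$. This symmetric form is definite, so up to sign it defines a polarization of $\mathcal E\otimes S$. Similarly $\xi$ comes from an endomorphism of $S$. At complex points these two homomorphisms descend to a principal polarization and to an endomorphism of $B$, cf. Subsection 3.2. As $\mathcal C$ is connected and all kernels involved are finite \'etale over it, they descend over $\mathcal C$. This defines $\Phi_{\iota,\lambda}$.

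The image of $\xi$ under the Rosati involution is $\xi^\dagger$. Thus $\|d\xi\|^2$ is at most the trace of $\xi\xi^\dagger$ on the first homology group. This trace is constant on $\mathcal C$ and equals $2g\scl(\xi\xi^\dagger)$, which is the right hand side of (2). \qed

\hd{3.4. Periods.} Let $\mathcal D$ be the complex manifold of pairs $(\ell,y)$, where $\ell\subset L_\C$ is an isotropic line on which $\langle x,\overline x\rangle$ is negative and where $y\in\ell^\perp/\ell$. The subspace $\ell H_\C$ is the $(-i)$-eigenspace of one of the complex structures of Subsection 3.1. The corresponding abelian variety has Lie algebra $H_\C/\ell H_\C$. The left multiplication by a vector of $\ell^\perp$ preserves $\ell H_\C$, and $\ell$ acts as $0$ on the quotient. So $y$ acts on the Lie algebra and we get a holomorphic map $\Psi:\mathcal D\to\mathcal V(\C)$.

\hd{3.4.1. Lemma.} {\it The differential of $\Psi$ is everywhere injective, and}
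$$b(\iota,\lambda;\tau)=\Psi\bigl(\C\iota(\omega),\ N(-i\iota(J)+t_1\lambda)\bigr).\leqno(3)$$

\pf We have $L_\C\cap\ell H_\C=\ell$. So the map $\ell\mapsto\ell H_\C$ from the quadric to a Grassmannian is injective. It is $\Spin(L_\C)$-equivariant and therefore its differential is injective. By letting $y$ act on the class of $1$, we get that the linear map $\ell^\perp/\ell\to\End(H_\C/\ell H_\C)$ is injective as well. This proves the first part.

The $(-i)$-eigenspace of $\rho(J)$ is $\rho(\omega)H_\C=\iota(\omega)H_\C$. On the quotient $\rho(J)$ acts as $i$. Thus $z$ acts on it as $-i\iota(J)$, cf. (1). So (3) holds. \qed

\section*{4. Collisions in positive characteristic}

The point of $\mathcal C$ defined by $\tau$ is algebraic, and it is integral at each odd place of good reduction for $E$. By Lemma 3.3.1, the same holds for all the points $b(\iota,\lambda;\tau)$. We count their reductions.

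\hd{4.1. Proposition.} {\it Let $R\ge1$ be such that $R\sqrt X\le m$. Let $\PP$ be a place of $\overline\Q$ above an odd prime in $\mathcal P(X,t)$. Then the points $b(\iota,\lambda;\tau)$ with $Q(\lambda)\le3rR^2$ have $O(m^{3r+60})$ distinct reductions in $\mathcal V(\overline\F_p)$.}

\pf We divide the proof into three parts.

\smallskip{\bf Passage to a special point.} Let $v$ be as in Subsection 1.3 and let $D:=\deg(v)\le X$. We lift the reduction of $E$ together with $v$ to an elliptic curve $E'$ over $O_\PP$, cf. 2.2 (a). The level $4N$ structure lifts uniquely, and its Weil pairing is unchanged because $p$ is odd. We get a point of $\mathcal C(O_\PP)$ that has the same reduction as the point defined by $\tau$. As a complex point it is defined by some $\tau'$. By Lemma 3.3.1, the points $b(\iota,\lambda;\tau)$ and $b(\iota,\lambda;\tau')$ have the same reduction for every $(\iota,\lambda)$. Thus we can replace $\tau$ by $\tau'$.

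We view $v$ as a matrix in $M_2(\Z)$ of trace $0$. It is a real multiple of $J_{\tau'}$ and $Q(v)=D$. It acts on $\Lie(E')$ as a number $\delta$ such that
$$\delta^2=-D,\qquad\delta\equiv t\pmod\PP.\leqno(4)$$
We write $v=\alpha v_0$, where $v_0\in W$ is primitive and $2\alpha$ is a positive integer. Let $W_v:=W\cap v^\perp$. It is negative definite and, as $W$ is unimodular, it has determinant $Q(v_0)=D/\alpha^2$.

\smallskip{\bf Three invariants.} To $(\iota,\lambda)$ we attach the restriction $\jmath$ of $\iota$ to $W_v$, the lattice $\Lambda:=L\cap\jmath(W_v)^\perp$, and the vector $y:=\iota(v)/D\in\Lambda_\Q$. The lattice $\Lambda$ is positive definite of rank $n:=r+8$. We check that the reduction of $b(\iota,\lambda;\tau')$ is determined by the triple
$$\jmath,\qquad y\bmod\Lambda,\qquad\lambda-\frac{t}{t_1}\,y.\leqno(5)$$

By Fact 3.2.1 (b), $\jmath$ determines the complex structure on $H_\R$. Thus it determines the abelian variety $B$ together with its polarization and level structure. Each $\mu\in\Lambda$ commutes with this complex structure and so it defines an endomorphism of $B$. From (1) we get $d(\iota(v))=\delta\,dz$, i.e., $dz=-\delta\,dy$. Therefore
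$$d\xi=N(t_1\,d\lambda-\delta\,dy).$$
Suppose that $(\iota,\lambda)$ and $(\iota',\lambda')$ have the same triple (5). Then $\mu:=y-y'\in\Lambda$ and $t_1(\lambda-\lambda')=t\mu$. Thus
$$d\xi-d\xi'=N(t-\delta)\,d\mu .$$
The endomorphism $\mu$ extends to the abelian scheme over $O_\PP$ that extends $B$. So by (4) the two markings have the same reduction, as required.

\smallskip{\bf Counting the triples.} By Fact 3.2.1 (a), it suffices to let $\jmath$ run through representatives of its possible $\Gamma$-orbits. Let
$$\Delta:=\det(\jmath(W_v))=m^4D/\alpha^2\le4m^6 .$$
As $L$ is unimodular, we have $\det(\Lambda)\le\Delta$. So there are $O(\Delta^{n/2+1})$ possible isometry classes for $\Lambda$, cf. Lemma 2.3. The $O(L)$-orbit of $\jmath$ is determined by $\Lambda$ and by the subgroup $L/(\jmath(W_v)\oplus\Lambda)$ of the discriminant group of $\jmath(W_v)\oplus\Lambda$. This subgroup is a quotient of $L/\Lambda\simeq\Z^2$, and the discriminant group has order at most $\Delta^2$. Thus there are at most $\Delta^4$ such subgroups. As the image of $\Gamma$ has finite index in $O(L)$, the number of $\Gamma$-orbits is $O(\Delta^{n/2+5})$.

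We now fix $\jmath$. For $\mu\in\Lambda$, the integral linear form $w\mapsto\langle\iota(w),\mu\rangle$ on $W$ vanishes on $W_v$. So it equals $c\langle w,v_0\rangle$ for some $c\in\Z$, and $\langle y,\mu\rangle=c/\alpha$. Hence $2\alpha y\in\Lambda^*$. There are therefore at most $(2\alpha)^n\Delta$ possibilities for $y\bmod\Lambda$.

We fix this class as well. As $t/t_1\in\{0,1\}$, the third vector of (5) lies in a fixed coset of $\Lambda$. Its length is at most $\sqrt{3r}\,R+m/\sqrt D$. Distinct points of the coset are at distance at least $1$. So there are $O((R+m/\sqrt D)^n)$ possibilities for this vector.

As $\alpha\sqrt\Delta=m^2\sqrt D$ and $R\sqrt D\le m$, the total number of triples is
$$\ll\Delta^6\bigl(m^2\sqrt D\bigr)^n\bigl(R+m/\sqrt D\bigr)^n\ll m^{36}\,m^{3n}=m^{3r+60}.$$
\qed

\section*{5. Independence in characteristic $0$}

Let $0<\varepsilon\le1/8$. From now on we take
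$$r:=\lceil61/\varepsilon\rceil,\qquad R:=\lceil X^\varepsilon\rceil,\qquad R^2\sqrt X\le m<2R^2\sqrt X,\qquad u:=\lfloor m/\log m\rfloor,\leqno(6)$$
and we assume that $X$ is large in terms of $K$, $E$, and $\varepsilon$. Thus $m\le X$ and $|t_1|R\le m/R$. Let $|w|$ be the euclidean norm on $W^*=\Z^3$. We define
$$\mathcal I:=\{(w,l)\in W^*\times\Z\ \mid\ |w|\le u,\ |l|\le R\},\qquad P(w,l):=\bigl(w(\omega),\ w(J)+it_1l\bigr)\in\C^2 .$$
Lemma 5.1 solves an interpolation problem on $P(\mathcal I)$. In Subsection 5.2 we construct marked embeddings indexed by $\mathcal I^r$. Proposition 5.3 transfers Lemma 5.1 to them.

\hd{5.1. Lemma.} {\it There exist entire functions $F_s(Z,Y)$ on $\C^2$, indexed by $s\in\mathcal I$, with the following two properties.

{\bf (a)} For each fixed $C$, we have $|F_s(Z,Y)|\le\exp(O_C(Rm^{3/2}\log^4m))$ for $|Z|,|Y|\le Cm$.

{\bf (b)} The matrix $A:=(F_s(P(s')))_{s,s'\in\mathcal I}$ is invertible and $\|A^{-1}\|_\infty\le2$. Here $\|\ \|_\infty$ is the largest sum of the absolute values in a row.}

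\pf We first separate nearby points by a polynomial. Then we suppress the distant points by exponential factors.

\smallskip{\bf Choice of a scale.} For $0<\sigma\le m$ we consider the convex body
$$\mathcal R_\sigma:=\{w\in W^*_\R\ \mid\ |w(\omega)|\le\sigma,\ |w(J)|\le\sigma^2/m\}.$$
Its volume is $\asymp\sigma^4/m$ and its diameter is $O(\sigma)$. The numbers $n_1\ge n_2\ge n_3$ of 2.2 (d) depend continuously on $\sigma$. For $\sigma=m$ they are all $\asymp m$, and so $n_1<n_2n_3$. For small $\sigma$ we have $n_3<1$, and so $n_1>n_2n_3$. Thus we can fix $\sigma$ such that $n_1=n_2n_3$. Let $\mathcal R:=\mathcal R_\sigma$. We have $n_3=n_1/n_2\ge1$. From 2.2 (d) and $n_1\ll\sigma$ we get
$$1\le n_1\asymp\sigma^2/\sqrt m,\qquad\sigma^2\ll m.\leqno(7)$$

Let $w_0\in W^*$ attain the first minimum; it is primitive and it lies in $\mathcal R$. If $w\in\mathcal R\cap W^*$, then $w+cw_0\in2\mathcal R$ for all integers $c$ with $|c|\le n_1$. As $2\mathcal R$ has $O(n_1^2)$ lattice points, the set $\mathcal R\cap W^*$ meets only $O(n_1)$ cosets of $\Z w_0$. Moreover $\Z w_0$ has at most $2n_1$ non-zero points in $\mathcal R$.

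\smallskip{\bf A polynomial.} Let $w\in\mathcal R\cap W^*$ be outside $\Z w_0$. The commutator of two of the matrices $e_j$ is $\pm2$ times the third. Thus $(w_0\wedge w)(x,x')=\frac12w'([x,x'])$ for a non-zero $w'\in W^*$ with $|w'|\ll m^2$. As $[\omega,J]=2i\omega$, we get
$$\det\bigl(P(w_0,0),P(w,0)\bigr)=i\,w'(\omega).$$
But $2w'(\omega)$ is the value at $\tau$ of a non-zero integral polynomial of degree at most $2$ whose coefficients are $O(m^2)$. By 2.2 (b), this determinant has absolute value at least $\exp(-O(\log^4m))$. The affine function
$$1-\frac{\det(P(w_0,0),(Z,Y))}{\det(P(w_0,0),P(w,0))}$$
is $1$ at the origin and vanishes on $P(w+\Z w_0,0)$. We take one such function for each non-trivial coset that meets $\mathcal R$. For each non-zero $w\in\mathcal R\cap\Z w_0$ we also take an affine function with bounded coefficients which is $1$ at the origin and $0$ at $P(w,0)$.

Let $\Pi$ be the product of these $O(n_1)$ functions. We have $\Pi(0,0)=1$ and $\Pi(P(w,0))=0$ for all non-zero $w\in\mathcal R\cap W^*$. We can choose an integer $T\asymp n_1\log^4m$ such that
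$$|\Pi(Z,Y)|\le\frac{e^T}{2\,\#\mathcal I}\qquad\text{for }|Z|,|Y|\le m^2.\leqno(8)$$

\smallskip{\bf The functions.} Let $\kappa:=T/\sigma^2$, $\theta:=3m/\sigma^2$, and $\beta:=T(1+\theta|t_1|)$. Let $G(x):=\sin(\theta x)/(\theta x)$. We have $|G(x)|\le e^{\theta|\operatorname{Im}x|}$ for all $x\in\C$, and $|G(x)|\le e^{-1}$ for real $x$ with $|x|\ge\sigma^2/m$. For $s=(w,l)\in\mathcal I$ we write $P(s)=(Z_s,Y_s)$ and we define
$$F_s(Z,Y):=\Pi(Z-Z_s,Y-Y_s)\;G(Y-Y_s)^T\,\exp\Bigl(2\kappa\overline{Z_s}Z-\kappa|Z_s|^2-\frac{2i\beta lY}{t_1}-\beta l^2\Bigr).$$
By (7) we have $T/\sigma^2\asymp m^{-1/2}\log^4m$ and $\theta\gg1$; thus $\beta\ll T\theta|t_1|$. Also $Z_s,Y_s=O(m)$. So for $|Z|,|Y|\le Cm$, the number $\log|F_s(Z,Y)|$ is at most a constant times
$$T+\kappa m^2+T\theta m+\beta Rm/|t_1|\ \ll\ Rm^2\,T/\sigma^2\ \ll\ Rm^{3/2}\log^4m .$$
Thus (a) holds.

For $s'=(w',l')\in\mathcal I$ let $\Omega_{s'}:=\exp(\kappa|Z_{s'}|^2+\beta l'^2)\ge1$. We have
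$$\frac{|F_s(P(s'))|}{\Omega_{s'}}=\bigl|\Pi(P(s')-P(s))\bigr|\cdot\Bigl(|G(Y_{s'}-Y_s)|^T\,e^{-\kappa|Z_{s'}-Z_s|^2}\,e^{-\beta(l'-l)^2}\Bigr).\leqno(9)$$
This is $1$ if $s'=s$. Let $s'\ne s$. If $l'\ne l$, then the factor in parentheses is at most $e^{-T}$, by the choice of $\beta$. If $l'=l$ and $w'-w\notin\mathcal R$, then $Y_{s'}-Y_s$ is real and the same bound holds, by the choices of $\kappa$ and $\theta$. If $l'=l$ and $w'-w\in\mathcal R$, then the factor $\Pi$ vanishes. By (8), in all three cases (9) is at most $1/(2\,\#\mathcal I)$.

Thus $A=A'\operatorname{diag}(\Omega_{s'})$, where the diagonal entries of $A'$ have absolute value $1$ and its off-diagonal part has norm at most $1/2$. So (b) holds. \qed

\hd{5.2. A family of marked embeddings.} We define $\iota_1:W\to L$ by
$$\iota_1(e_0):=(m-u)f_0,\qquad\iota_1(e_1):=(m+u)f_1,\qquad\iota_1(e_2):=(m+u)f_2 .$$
The form $Q_1:=m^2Q-Q\circ\iota_1$ on $W$ is diagonal, with entries $2mu-u^2$, $2mu+u^2$, and $2mu+u^2$. Let $\s=((w_j,l_j))_{1\le j\le r}\in\mathcal I^r$. The form
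$$Q_1(x)+3rR^2x_3^2-\sum_{j=1}^r\bigl(w_j(x)+l_jx_3\bigr)^2,\qquad(x,x_3)\in W\oplus\Z,$$
has integral Gram matrix and is at least $(mu-2ru^2)|x|^2+rR^2x_3^2$. As $X$ is large, it is positive definite. By 2.2 (c) we can write it as $\sum_{j=r+1}^{r+7}(w_j(x)+l_jx_3)^2$, with $w_j\in W^*$ and $l_j\in\Z$. We fix one such expression and we define
$$\iota_\s(x):=\iota_1(x)+\sum_{j=1}^{r+7}w_j(x)c_j,\qquad\lambda_\s:=\sum_{j=1}^{r+7}l_jc_j .$$
We have $Q(\iota_\s(x)+x_3\lambda_\s)=m^2Q(x)+3rR^2x_3^2$. So $(\iota_\s,\lambda_\s)$ is a marked embedding and $Q(\lambda_\s)=3rR^2$. Let
$$b_\s:=b(\iota_\s,\lambda_\s;\tau)\in\mathcal V(\overline\Q),\qquad\mathcal N:=\#\mathcal I^r .$$
As $R^r\ge X^{61}\ge m^{61}$, we have
$$\mathcal N\gg(u^3R)^r\gg m^{3r+61}(\log m)^{-3r}.\leqno(10)$$

\hd{5.3. Proposition.} {\it There exist an integer $k$ with $1\le k\ll Rm^{3/2}\log^4m$ and $\mathcal N$ monomials of degree $k$ in the $\Theta_j$ whose matrix of values at the points $b_\s$ has non-zero determinant.}

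\pf We consider the points
$$y_\s:=\bigl(\C\iota_\s(\omega),\ (-i\iota_\s(J)+t_1\lambda_\s)/m\bigr)\in\mathcal D .$$
By (3), $b_\s$ is obtained from $\Psi(y_\s)$ by multiplying the marking by $Nm$. This multiplies each monomial by a non-zero constant that does not depend on $\s$. Thus it suffices to prove the Proposition for the points $\Psi(y_\s)$.

Let $\iota_0:W\to L$ take each $e_j$ to $f_j$. For $1\le j\le r+7$ we have $|w_j|^2\ll mu$. Also $|t_1|R/m\le1/R$. So as $X\to\infty$ the points $y_\s$ tend to the point $o:=(\C\iota_0(\omega),-i\iota_0(J))$, uniformly in $\s$ and $t$.

By Lemmas 2.4.1 (a) and 3.4.1, there is a section, say $\Theta_0$, which does not vanish at $\Psi(o)$, and some of the ratios $\Theta_j/\Theta_0$ are local coordinates on $\mathcal D$ at $o$. We fix a small closed polydisc $U$ centred at $o$ in these coordinates. As $\tau\ne0$, we can assume that for $(\ell,y)\in U$ the $f_1$-coordinate does not vanish on $\ell$. The set $U$ does not depend on $X$ or $t$. Thus we can assume that all $y_\s$ lie in the concentric polydisc whose radii are four times smaller.

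For $(\ell,y)\in U$, let $\zeta\in\ell$ be the vector with the same $f_1$-coordinate as $\iota_1(\omega)$. Let $\eta\in\ell^\perp$ be the representative of $imy$ with the same $f_1$-coordinate as $\iota_1(J)$. Let $Z_j$ and $Y_j$ be the $c_j$-coordinates of $\zeta$ and $\eta$. They are holomorphic functions on $U$ and they are $O(m)$. At $y_\s$ we have $\zeta=\iota_\s(\omega)$ and $\eta=\iota_\s(J)+it_1\lambda_\s$. So if $\s=(s_1,\dots,s_r)$, then
$$\bigl(Z_j(y_\s),Y_j(y_\s)\bigr)=P(s_j)\qquad(1\le j\le r).$$

Let $F_\s:=\prod_{j=1}^rF_{s_j}(Z_j,Y_j)$. The matrix $(F_\s(y_{\s'}))$ is $A^{\otimes r}$, and so its inverse has norm at most $2^r$, cf. Lemma 5.1 (b). By Cauchy's estimates, at the points $y_{\s'}$ the function $F_\s$ differs from its Taylor polynomial of degree $k$ at $o$ by $O(2^{-k}\sup_U|F_\s|)$. By Lemma 5.1 (a), this is less than $2^{-r}/\mathcal N$ for a suitable $k\ll Rm^{3/2}\log^4m$. For such a $k$, the matrix of values of the Taylor polynomials is invertible.

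After multiplication by $\Theta_0^k$, these polynomials are linear combinations of monomials of degree $k$ in the $\Theta_j$. So the matrix of values of all such monomials has rank $\mathcal N$. \qed

\section*{6. Proofs of the results of Section 1}

\hd{6.1. Proof of 1.3.1.} Each $\p\in\mathcal P(X,t)$ divides $D+t^2$ for some integer $D$ with $1\le D\le X$. This settles the case of bounded $X$. So we can assume that $X$ is large, and we use the notations of Section 5.

Let $K':=K(E[12N])$. The curve $E$ is semistable over $K'$. The extension $K'/K$ is unramified at each prime of good reduction that does not divide $6$. By Lemma 3.3.1, the points $b_\s$ are defined over $K'$ and their abelian varieties $B_\s$ are semistable. Their stable Faltings heights satisfy
$$h(B_\s)\le g\,h(E)+g\log N\le O(\log X),$$
cf. [8, Lemma 5]. Let $\mathcal L_\s$ be the metrized Hodge line bundle of the N\'eron model of $B_\s$. The determinant of Proposition 5.3 is a non-zero element
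$$\Xi\in\bigotimes_{\s\in\mathcal I^r}\mathcal L_\s^{\nu k};$$
it is integral by Lemma 2.4.1 (c).

By Lemma 2.4.1 (b) and (2), at each complex embedding of $K'$ all the entries of the matrix have norm at most $\exp(O(k\log X))$. As $\log(\mathcal N!)\ll\mathcal N\log X$, we get $\log\|\Xi\|\le O(\mathcal Nk\log X)$ at each such embedding. We compute the arithmetic degree of the above line bundle by means of $\Xi$. With $\mathfrak q$ running through the primes of $K'$, we get
$$\frac1{[K':\Q]}\sum_{\mathfrak q}\operatorname{ord}_{\mathfrak q}(\Xi)\log q_{\mathfrak q}=\nu k\sum_\s h(B_\s)+\frac1{[K':\Q]}\sum_{K'\hookrightarrow\C}\log\|\Xi\|\ \le\ O(\mathcal Nk\log X).\leqno(11)$$

Let $\p\in\mathcal P(X,t)$ be prime to $6$ and let $\mathfrak q$ divide $\p$. We apply Proposition 4.1 to a place of $\overline\Q$ above $\mathfrak q$. By (10), the points $b_\s$ have at most $\mathcal N/2$ distinct reductions modulo $\mathfrak q$. We trivialize each $\mathcal L_\s$ at $\mathfrak q$. Points with the same reduction give columns which are proportional modulo $\mathfrak q$. So the reduced matrix has rank at most $\mathcal N/2$, and therefore $\operatorname{ord}_{\mathfrak q}(\Xi)\ge\mathcal N/2$.

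As $\p$ is unramified in $K'$, we have $\sum_{\mathfrak q|\p}\log q_{\mathfrak q}=[K':K]\log q_\p$. All the terms on the left of (11) are non-negative. Thus (11) and (6) imply
$$\sum_{\p\in\mathcal P(X,t)}\log q_\p\ \ll\ k\log X\ \ll\ Rm^{3/2}\log^5X\ \ll\ X^{3/4+4\varepsilon}\log^5X .$$
No constant depends on $t$. By replacing $\varepsilon$ with $\varepsilon/5$ we get Theorem 1.3.1. \qed

\hd{6.2. Proofs of 1.1 and 1.3.2.} There are $O(\sqrt x)$ primes $\p$ of norm at most $x$ whose norm is not a prime number. We can ignore them. By Hasse's bound we can assume that $|a|\le2\sqrt x$.

Suppose that $q_\p=p\le x$ and $a_\p=a$. Let $\varphi$ be the Frobenius endomorphism of $E_\p$ and let $v:=a-2\varphi$. We have $\operatorname{Tr}(v)=0$ and $0<\deg(v)=4p-a^2\le4x$. As $d\varphi=0$, we have $dv=a$. Thus $\p\in\mathcal P(4x,a)$, and Main Theorem 1.1 follows from Theorem 1.3.1.

If $q_\p=p\ge7$, then $p$ divides $p+1-a_\p$ if and only if $a_\p=1$. This proves Corollary 1.3.2 (a). We get Corollary 1.3.2 (b) by adding the bounds of Main Theorem 1.1 over all integers $a$ with $|a|\le x^{1/4-\delta}$. \qed

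\hd{6.3. Remark.} The hypothesis $\End(E_\C)=\Z$ is used only through 2.2 (b), in the construction of $\Pi$. It cannot be dropped: an elliptic curve over $\Q$ with complex multiplication has trace $0$ at half of the primes.

\end{document}
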